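\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\abs}[1]{\left\lvert{#1}\right\rvert}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\IFS}{IFS}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Ergodicity in generic families of semigroups]{Non-ergodic pairs of conservative diffeomorphisms have infinite codimension}
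\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every member of a $C^r$ generic finite-parameter family of pairs of volume-preserving or symplectic diffeomorphisms generates an ergodic, hence transitive, semigroup. This holds in every dimension at least two, and also when one generator is prescribed, for instance as any real-analytic map other than the identity.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $d\ge2$ with a volume form or a symplectic form $\omega$, of total volume one. We write $\diff^r_\omega(M)$ for the group of $C^r$ diffeomorphisms preserving $\omega$, and call them conservative. A \emph{$k$-parameter $C^r$ family} is a family $f_\sigma\in\diff^r_\omega(M)$, $\sigma\in[0,1]^k$, such that $(\sigma,x)\mapsto f_\sigma(x)$ is $C^r$. With the $C^r$ topology these families form a Baire space. We prove the following.

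\begin{theorem}\label{th:main}
Let $k\ge0$ and $r\in\{2,3,\dots,\infty\}$. There is a residual set of pairs $(f_\sigma,g_\sigma)$ of $k$-parameter $C^r$ families for which $\IFS(f_\sigma,g_\sigma)$ is ergodic, and hence transitive, for \emph{every} $\sigma\in[0,1]^k$. When $k=0$ this also holds for $r=1$.
\end{theorem}

The iterated function system $\IFS(f,g)$ is \emph{ergodic} if every measurable set invariant under $f$ and $g$ has volume $0$ or $1$. In that case almost every orbit of the group is dense, and by \cite[\S2]{KN} the system is \emph{transitive}: some branch of an orbit of the semigroup is dense. Since $k$ is arbitrary, the theorem says that non-ergodicity has infinite codimension. It is in fact enough to perturb one generator.

\begin{theorem}\label{th:fixed}
Suppose that $f\in\diff^2_\omega(M)$ satisfies, for some $C,\alpha>0$ and all $\eps>0$,
\begin{equation}\label{eq:thinf}
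\vol\{x:\dist(f(x),x)\le\eps\}\le C\eps^\alpha .
\end{equation}
Let $k\ge0$ and $r\in\{2,3,\dots,\infty\}$. Then for a residual set of $k$-parameter $C^r$ families $g_\sigma$, the system $\IFS(f,g_\sigma)$ is ergodic for every $\sigma$.
\end{theorem}

Condition \eqref{eq:thinf} holds for every $C^\infty$ map that is nowhere infinitely tangent to the identity, by the usual sublevel set estimate. In particular it holds for every real-analytic $f\ne\mathrm{id}$. It also holds for every $f\neq\mathrm{id}$ of finite order, because such a map is linearizable near its fixed points.

Koropecki and Nassiri \cite{KN} proved that a generic pair is transitive when $d=2$, extending work of Moeckel \cite{Moe} on twist maps (see also \cite{LC}). Their proof also allows one to prescribe $f$, provided that it is Moser generic. They conjectured transitivity in higher dimensions, and asked whether a generic pair is robustly transitive, ergodic or minimal. The case $k=0$ of Theorem \ref{th:main} contains their theorem, their conjecture and the question on ergodicity.

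Much of the later work relies on hyperbolicity on average. Dolgopyat and Krikorian \cite{DK} proved stable ergodicity near generating rotations of even-dimensional spheres. Zhang \cite{Zh} obtained transitivity for a prescribed map with a sufficiently H\"older dominated splitting, together with a large number of generic maps. DeWitt and Dolgopyat \cite{DD} showed that coexpansion on average gives an essential spectral gap, and DeWitt, Dolgopyat and Zhang \cite{DDZ} proved ergodicity under a stronger condition of this type. For a single volume-preserving map, Tang and Li \cite{TL} recently proved that ergodicity is $C^1$ generic; KAM theory rules this out for large $r$.

Theorem \ref{th:main} cannot be obtained by verifying such a hyperbolicity condition, because these conditions fail in finite codimension. So do the other two properties in the question of \cite{KN}.

\begin{remark}\label{rem:sharp}
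Fix $p\in M$ and a finite $j\geq1$. Take a smooth family whose $j$-jets at $p$ parametrize a neighborhood of the jet of $(\mathrm{id},\mathrm{id})$ among pairs of conservative jets. By a degree argument, every $C^j$-close family has a member with exactly that jet. This member fixes $p$, so it is not minimal. Its derivatives at $p$ are trivial and small balls around $p$ are almost invariant, so it is neither expanding nor coexpanding on average and has no spectral gap in $L^2$. If it is smooth, it is a $C^j$ limit of pairs equal to the identity near $p$, so it is not $C^j$ robustly transitive. Thus for finite $r$ and large $k$, ``residual'' cannot be replaced by ``open and dense'' in Theorem \ref{th:main}.
\end{remark}

\begin{remark}
In Theorem \ref{th:fixed} it is not enough that the fixed set of $f$ be nowhere dense. On $S^2$, let $f$ twist inside each of a family of disjoint disks whose union is dense and whose radii have very small sum, and be the identity elsewhere. If $g$ is $C^\infty$ close to an integrable twist map, its KAM circles form a uniformly Lipschitz lamination of definite measure \cite{Po}. Two of these circles then miss all the disks, and they bound an annulus invariant under $f$ and $g$.
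\end{remark}

We have not been able to decide the intermediate case.

\begin{question}
Does Theorem \ref{th:fixed} hold whenever the fixed set of $f$ has zero volume?
\end{question}

The proof goes as follows. We compose both generators with one random diffeomorphism, chosen once and for all, which has independent affine pieces at every scale. In \S\ref{sec:random} we show that many coincidences at well-separated places are very unlikely, so unlikely that they can be excluded for all parameters and all initial points at once. In \S\ref{sec:trees} and \S\ref{sec:isolated} we deduce that a random branch of an orbit has isolated points, unless it comes close to a small finite orbit. In \S\ref{sec:jets} the perturbation at these points is used to spread out the $1$-jets of long words. In \S\ref{sec:bands} we apply this to an invariant set. At a given point and scale, either most words expand a given covector, or some words act almost as small translations. In both cases the corresponding frequency band carries little energy. In \S\ref{sec:proof} we conclude that the set is locally trivial away from the small finite orbits, which do not disconnect $M$.

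Several ideas come from elsewhere. Playing box dimension against many independent perturbations is the method of \cite{SYC}, \cite{Moe} and \cite{KN}. Random locally affine perturbations at many scales are used in \cite{TL}. Lemma \ref{lem:tangle} is modelled on the absence of tangles in random graphs \cite{Fr}, and the passage from non-concentration of words to decay at high frequencies follows the philosophy of \cite{BG}. The link between growth of covectors and regularity of invariant sets is from \cite{DD}, and the wave packets are those of \cite{CF}.

\section{Random perturbations and tests}\label{sec:random}

Fix a Riemannian metric with the same volume as $\omega$, and a finite atlas in which $\omega$ is standard. In these charts, derivatives of conservative maps belong to $G=\mathrm{SL}(d,\R)$ or $\mathrm{Sp}(d,\R)$. Put $d_G=\dim G$. A \emph{jet} is a conservative $1$-jet at a given source point, that is, a point of $M$ together with a matrix in $G$. Let $\Vol$ be the product of volume and Haar measure. Since $G$ is unimodular, $\Vol$ is preserved by composition with conservative maps on either side.

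\begin{definition}
A \emph{finite-dimensional family} is a compact set $\mc K\subset\diff^2_\omega(M)^2$ with finite upper box dimension for the $C^1$ distance. It is \emph{thin} if there are $C>0$ and $\alpha\in(0,1]$ such that
$\vol\{y:\dist(F_0y,F_1y)\le\eps\}\le C\eps^\alpha$ for all $(F_0,F_1)\in\mc K$ and $\eps>0$.
\end{definition}

Fix a finite-dimensional family $\mc K$, an integer $r\ge2$ and a small $\eta>0$. We construct a random $h\in\diff^r_\omega(M)$. For each small dyadic $s$ choose a maximal $s$-separated subset of $M$; its points $a$ are the \emph{cells} of scale $s$. In a chart centered at $a$, choose $Y_a$ uniformly in the ball of radius $\eta s^{r+d+2}$ of the space of conservative affine vector fields, independently for all cells. Cutting off a primitive of $Y_a$ gives a conservative field equal to $Y_a$ on $B(a,2s)$, supported in $B(a,3s)$, and of $C^{r+1}$ norm $O(\eta s^{d+1})$. Let $h$ be the composition of the time-one maps of all these fields, arranged by scale. The sum of their norms is $O(\eta)$. So the partial compositions, which are smooth, converge in $C^r$, and $h$ is $O(\eta)$-close to the identity in $C^r$. The jets of $h^{\pm1}$ lie in a fixed compact set $\mc J$.

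Given a small $\rho$, take the dyadic $s\in(\rho/40,\rho/20]$ and condition on all other scales. Then $h=U\circ H\circ V$, where $U,V$ are fixed and $2$-bi-Lipschitz and $H$ is the part of scale $s$. Call $V^{-1}B(a,s)$ the \emph{core} of $a$, and $V^{-1}\overline{B}(a,4s)$ its \emph{zone}. The following hold, for some constant $A_0$.
\begin{itemize}
\item There are $O(\rho^{-d})$ cells, their cores cover $M$, and their zones have diameter at most $\rho$.
\item The germ of $h$ at a point outside the zone of $a$ does not depend on $Y_a$.
\item If $y$ is in the core of $a$ and all variables but $Y_a$ are fixed, the law of the jet of $h$ at $y$ is at most $\rho^{-A_0}\Vol$.
\end{itemize}
Indeed, the factors of $H$ have total displacement less than $s/4$. So at a point of the core the factor of $a$ acts as the affine map $\exp Y_a$, and $G\ltimes\R^d$ acts simply transitively on jets. These are the only properties of the law of $h$ that we use, and $h^{-1}$ has them too.

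For $\sigma=(F_0,F_1)\in\mc K$ put
\[S_0=F_0\circ h,\qquad S_1=F_1\circ h.\]
A word $w=e_1\cdots e_j$ in the letters $0,1$ also denotes the map $S_{e_j}\circ\dots\circ S_{e_1}$. Its prefix of length $i$ is $w_i$, and the points $x_i=w_i(x)$ form its \emph{branch} from $x$. The symbol $\PP$ always refers to a uniformly random word, with $h$ fixed, while ``almost surely'' refers to $h$. A \emph{tree} is a nonempty finite set $T$ of words closed under taking prefixes. We write $\partial T$ for the set of the $\abs T+1$ words outside $T$ obtained by adding one letter to a word of $T$.

Constants $C,c>0$ may change from line to line. They do not depend on $h$, $\sigma$ or $x$, but the meaning of ``small'' and ``large'' in an almost sure statement may depend on $h$. There is $\kappa$ such that $\mc K\times M$ has a $t$-net with at most $t^{-\kappa}$ elements for small $t$. Fix $L$ so large that the maps $S_e^{\pm1}$ are $e^L/2$-Lipschitz, and that moving $(\sigma,x)$ by $t$ moves the jet of a word of length $n\geq1$ by at most $e^{Ln}t$.

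\begin{definition}
A \emph{test} consists of $\sigma\in\mc K$, $x\in M$, a tree $T$, a marked word $v\in T$, and a Borel condition on the jets at $x$ of the words in $T\cup\partial T$. The points $w(x)$, $w\in T$, are its \emph{sites}, and $v(x)$ is its \emph{mark}.

These jets are computed one letter at a time from the jets of $h$ at the sites. Suppose that at the word $v$, and only there, we use some $J\in\mc J$ instead of the jet of $h$, so that the later sites move accordingly. The \emph{target} is the set of $J$ for which the condition then holds. The test \emph{passes at level $p$} if its condition holds and its target has volume at most $p$. The mark is \emph{$\rho$-isolated from} a set $Z$ if it is at distance more than $\rho$ from $Z$ and from $w(x)$ for all $w\in T\sm\{v\}$.
\end{definition}

\begin{lemma}\label{lem:tests}
There is $A\geq1$ such that the following holds for small $\rho$. Given $K$ tests, the probability that for each $i$ the $i$th test passes at level $p$, with mark $\rho$-isolated from the sites of the preceding tests, is at most $(\rho^{1-A}p)^K$.
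\end{lemma}
\begin{proof}
Condition on the other scales as above. On the event in question, choose a cell $a_i$ whose core contains the $i$th mark. These cells are distinct, and there are $(C\rho^{-d})^K$ possible choices. Fix one.

Let $\mc T_i$ be the set of $J$ in the $i$th target such that, in the computation modified by $J$, all unmarked sites avoid the zones of $a_i,\dots,a_K$. By induction on the length of words, $\mc T_i$ does not depend on $Y_{a_i},\dots,Y_{a_K}$. If $\mc T_i\ne\emptyset$, neither does the $i$th mark. Let $E_i$ be the event that this mark is in the core of $a_i$ and outside the zones of $a_{i+1},\dots,a_K$, that $\Vol\mc T_i\le p$, and that the jet of $h$ at the mark lies in $\mc T_i$.

Our event, with this choice of cells, is contained in $\bigcap E_i$. The event $E_i$ does not depend on $Y_{a_j}$ for $j>i$, and it has probability at most $\rho^{-A_0}p$ given all variables but $Y_{a_i}$. Integrating in the order $Y_{a_K},\dots,Y_{a_1}$ gives the bound $(\rho^{-A_0}p)^K$.
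\end{proof}

\begin{lemma}\label{lem:moment}
Let $\mu$ be a probability measure on a measurable family of tests, each with at most $n$ sites, and let $K\geq1$. Outside an event of probability $\rho^K$, there is a set $Z$ of at most $Kn$ points such that
\[\mu\{\text{tests passing at level $p$ with mark $\rho$-isolated from $Z$}\}\le\rho^{-A}p .\]
\end{lemma}
\begin{proof}
If there is no such $Z$, choose $K$ tests in succession, taking for $Z$ the sites of those already chosen. This shows that the $K$-tuples described in Lemma \ref{lem:tests} have $\mu^K$-measure at least $(\rho^{-A}p)^K$. The expectation of that measure is at most $(\rho^{1-A}p)^K$, so Markov's inequality applies.
\end{proof}

The first application does not require $\mc K$ to be thin.

\begin{lemma}\label{lem:periodic}
For each $m\geq1$ there is $\alpha_m>0$ such that almost surely, for all small $\eps$ and all $\sigma\in\mc K$,
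\[\vol\{y:\dist(S_0^my,y)\le\eps\}\le\eps^{\alpha_m}.\]
Moreover, the periodic points of $S_0$ have zero one-dimensional Hausdorff measure.
\end{lemma}
\begin{proof}
Let $\eps$ be dyadic and $\rho=\eps^{1/(4A)}$. For $y\in M$, consider the test with sites $y,\dots,S_0^{m-1}y$, the last one marked, and condition $\dist(S_0^my,y)\le2\eps$. Its target has volume $O(\eps^d)$. Apply Lemma \ref{lem:moment} with $\mu=\vol$ and $K>4A(\kappa+1)$, for each $\sigma$ in an $e^{-Lm}\eps$-net. Let $Y(\eps)$ be the set of $y$ such that $\dist(S_0^my,y)\le\eps$ and the $m$ sites are more than $2\rho$ apart. By the Borel--Cantelli lemma, for small $\eps$ and all $\sigma$, the set $Y(\eps)$ is covered by $Km$ balls of radius $C\rho$ and a set of volume $\eps^{d-1/2}$.

If two sites are within $2\rho$, then $\dist(S_0^{m'}y,y)\le C\rho$ for some $0<m'<m$. So the first claim follows by induction on $m$. If $y$ has minimal period $m$, then $B(y,\eps/C)\subset Y(\eps)$ for all small $\eps$. The points with this property are covered by $Km$ balls of radius $C\rho$ and $C\eps^{-1/2}$ balls of radius $\eps$. These radii are summable over dyadic $\eps$, which gives the second claim.
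\end{proof}

\section{Separated trees and almost finite orbits}\label{sec:trees}

Until \S\ref{sec:proof} we assume that $\mc K$ is thin. A tree $T$ is \emph{$\rho$-separated at $x$} if the points $w(x)$, $w\in T$, are more than $\rho$ apart.

\begin{lemma}\label{lem:tangle}
There are $A_1,K_0$ such that almost surely the following holds for all small $\rho$ and all $\sigma,x$. If $T$ is $\rho$-separated at $x$ and its words have length at most $\log(1/\rho)$, then all but at most $K_0$ words $v\in\partial T$ satisfy $\dist(v(x),v'(x))>\rho^{A_1}$ for every other $v'\in T\cup\partial T$.
\end{lemma}
\begin{proof}
We may take $\rho$ dyadic. A \emph{collision} is a pair of distinct words $v,v'\in T\cup\partial T$ with $\abs v\ge\abs{v'}$ and $\dist(v(x),v'(x))\le\rho^{A_1}$. Let $v^-$ be $v$ without its last letter. To the collision we attach a test: its tree consists of the proper prefixes of $v$ and $v'$, its marked word is $v^-$, and its condition is $\dist(v(x),v'(x))\le2\rho^{A_1}$. If $v'$ is the other one-letter extension of $v^-$, the target has volume at most $C\rho^{A_1\alpha}$, by thinness. Otherwise $v'(x)$ is not affected by the jet used at $v^-$, and the target has volume at most $C\rho^{A_1d}$.

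Suppose that more than $2K$ distinct words occur as marked words. Go through them by increasing length, choosing a collision for each, but skipping those that belong to the tree of a test already chosen. The tree of $(v,v')$ has at most two words of length at least $\abs{v^-}$, so we obtain $K$ tests. Each mark is $\rho$-isolated from the sites of the preceding tests. After moving $(\sigma,x)$ to a $\rho^{A_1+2L}$-net, the tests still pass and the marks are $\rho/2$-isolated. There are at most $\rho^{-1}$ words of the allowed lengths. By Lemma \ref{lem:tests}, this situation has probability at most
\[\rho^{-\kappa(A_1+2L)}\rho^{-2K}(C\rho^{A_1\alpha-A})^K .\]
Choose $K\ge4\kappa/\alpha$ and then $A_1$ large. The bound is summable over dyadic $\rho$.

So for small $\rho$ there are at most $4K$ possibilities for $v$. Since $T$ is $\rho$-separated, each $v$ collides with at most one word ending in a given letter, and possibly with the empty word. We may take $K_0=16K$.
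\end{proof}

Fix $N\ge2K_0$. Consider all collections $(z_i)_{i\in I}$ of at most $N$ points, not necessarily distinct, together with permutations $\pi_0,\pi_1$ of $I$ and an index $i_0$. Define
\[\delta(x)=\inf\ \max\Big\{\dist(x,z_{i_0}),\ \max_{e,i}\dist(S_ez_i,z_{\pi_ei})\Big\},\qquad X(R)=\{\delta\ge e^{-R}\}.\]
Thus $\delta(x)$ measures how far $x$ is from having an orbit of at most $N$ points. It is $1$-Lipschitz in $x$ and Lipschitz in $\sigma$. Changing $i_0$ shows that $\delta(S_e^{\pm1}x)\le e^L\delta(x)$. Following the cycle of $i_0$ under $\pi_0$ gives
\begin{equation}\label{eq:deep}
\dist(S_0^mx,x)\le C\delta(x)\quad\text{for some }1\le m\le N .
\end{equation}
By Lemma \ref{lem:periodic}, the closed invariant set $P=\{\delta=0\}$ almost surely has zero one-dimensional Hausdorff measure, for every $\sigma$. As $d\geq2$, the set $M\sm P$ is connected and has full volume.

\begin{lemma}\label{lem:first}
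There are $c,C$ such that almost surely, for all large $k$, all $R\ge k$ and all $\sigma,x,z$,
\[\PP\big(x_k\in X(R),\text{ and $x_k$ is within $e^{-C^kR}$ of }\{z,x_0,\dots,x_{k-1}\}\big)\le e^{-ck}.\]
\end{lemma}
\begin{proof}
We first attach to each $y\notin P$ an increasing sequence of trees. Put $R_y=\max(R_0,\log(1/\delta(y)))$, with $R_0$ large. Suppose that $T$ has at most $N$ words and is $\rho$-separated at $y$, where $\rho\le e^{-R_y}$. Then some word of $\partial T$ sends $y$ to distance more than $e^{-L}\rho/2$ from all $w(y)$, $w\in T$. Otherwise $S_0$ and $S_1$ would induce injective maps of $T$, and we would get $\delta(y)<e^{-R_y}$. Starting from the empty word, we thus obtain a tree $T_0$ with $N$ words which is $\rho_0$-separated at $y$, where $\rho_0=e^{-R_y-CN}$.

The \emph{candidates} of stage $0$ are the words of $\partial T_0$. At stage $i$ we apply Lemma \ref{lem:tangle} to $T_i$, reject for good the exceptional candidates, and add the others to form $T_{i+1}$. The candidates of stage $i+1$ are the one-letter extensions of the words just added. Then $T_i$ is $\rho_0^{A_1^i}$-separated at $y$. Put $T(y)=\bigcup T_i$; its words of length at most $k$ belong to $T_k$.

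The number $n_i$ of candidates of stage $i$ satisfies $n_0>2K_0$ and $n_{i+1}\ge2(n_i-K_0)$, so $n_i\ge2^i$. Their lengths are between $i+1$ and $i+N$. Let $\tau$ be the first time at which an infinite random word leaves $T(y)$. Then $\PP(\tau=\infty)\ge2^{-N}$, and rejection at stage $i$ has probability at most $K_02^{-i}$. Hence, for some $\lambda>0$ depending only on $K_0$ and $N$,
\[\mathbb E[e^{\lambda\tau};\,\tau<\infty]\le1-2^{-N-1}.\]

To prove the lemma we may assume $x\in X(R+Lk)$, so that $x_0,\dots,x_k\in X(R+2Lk)$. Put $\tau_0=0$, and let $\tau_{l+1}$ be the first time at which the word read from time $\tau_l$ leaves $T(x_{\tau_l})$. By the Markov property, $\sum_l\mathbb E[e^{\lambda\tau_l};\tau_l<\infty]\le C$. So with probability at least $1-Ce^{-\lambda k/2}$, the last finite $\tau_l$ is at most $k/2$. In that case $x_{\tau_l},\dots,x_k$ are points of a tree which is $2e^{-C^kR}$-separated, for a suitable $C$. Then $x_k$ is not close to $x_i$ for $\tau_l\le i<k$. Each of the points $z,x_0,\dots,x_{\tau_l-1}$ is close to the endpoint of at most one word of length $k-\tau_l$ in that tree. Summing over $l$, the remaining probability is at most $C(k+1)2^{-k/2}$.
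\end{proof}

\section{Isolated points of a random branch}\label{sec:isolated}

The distances in Lemma \ref{lem:first} are doubly exponentially small. We improve them by using the lemma only on short pieces of a branch. Say that an index $i$ is \emph{$\rho$-isolated from $Z$} in $x_0,\dots,x_n$ if $x_i$ is at distance more than $\rho$ from $Z$ and from all $x_j$, $j\ne i$.

\begin{lemma}\label{lem:windows}
Fix $h$, $\sigma$ and $a>0$. Let $k_1\le k_2\le m/10$ and $m\le n$, with $k_1$ large in terms of $a$. Let $Z$ be finite and $\rho<e^{-R}/4$. Suppose that
\[k_2+1\le e^{ak_1/2},\qquad n(n+\abs Z)\le e^{ak_2/2},\]
and that for every initial point and every $z$,
\begin{align*}
\PP\big(x_{k_1}\in X(R+1)\text{ and is within $2\rho$ of }\{z,x_0,\dots,x_{k_1-1}\}\big)&\le e^{-ak_1},\\
\PP\big(x_{k_2}\in X(R+1)\text{ and is within $2\rho$ of }z\big)&\le e^{-ak_2}.
\end{align*}
Then the probability that $x_0,\dots,x_{m-1}\in X(R)$ and no $i<m$ is $\rho$-isolated from $Z$ in $x_0,\dots,x_n$ is at most $3k_2e^{-am/20}$.
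\end{lemma}
\begin{proof}
Call $j\le n$ a \emph{repeat} if $x_j\in X(R+1)$ and $x_j$ is within $2\rho$ of $Z$ or of some $x_i$ with $i<\min(j,m)$. On the event in question there are at least $m/2$ repeats. Indeed, the indices $i<m$ that are not repeats give points more than $2\rho$ apart. Each has a later point within $\rho$, and these later points are distinct repeats.

Discard the repeats $j<k_2$. Call a remaining one \emph{long} if $x_j$ is within $2\rho$ of $Z\cup\{x_0,\dots,x_{j-k_2}\}$, and \emph{short} otherwise. One of the two kinds occurs at least $m/5$ times.

Given the first $j-k_2$ letters, $j$ is a long repeat with probability at most $(n+\abs Z)e^{-ak_2}$. If there are $m/5$ long repeats, then $t=\lceil m/(5k_2)\rceil$ of them are congruent modulo $k_2$. This has probability at most
\[k_2\big(n(n+\abs Z)e^{-ak_2}\big)^t\le k_2e^{-am/10}.\]
A short repeat satisfies $j<2m$, and $x_j$ is within $2\rho$ of one of the $k_2$ preceding points. Given the first $j-k_1$ letters, this has probability at most $(k_2+1)e^{-ak_1}\le e^{-ak_1/2}$. Using classes modulo $k_1$, the probability of $m/5$ short repeats is at most $k_12^{2m/k_1+1}e^{-am/10}\le2k_1e^{-am/20}$.
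\end{proof}

\begin{lemma}\label{lem:second}
There are $c,C$ such that almost surely, for all large $l$, all $R\ge l$ and all $\sigma,x,z$,
\[\PP\big(x_l\in X(R)\text{ and }\dist(x_l,z)\le e^{-l^CR}\big)\le e^{-cl}.\]
\end{lemma}
\begin{proof}
We may assume that $R$ is an integer and $x\in X(R+Ll)$. Let $\rho=e^{-l^{C_1}R}$ with $C_1$ large, and move $(\sigma,x,z)$ to a $\rho^{A+2}$-net. Every branch of length $l$ then lies in $X(R+2Ll+1)$. Lemma \ref{lem:first} allows us to apply Lemma \ref{lem:windows} with $m=n=l$ and $k_1=k_2=\lceil C\log l\rceil$. So for any $Z$ with $\abs Z\le l^2$, some $i<l$ is $\rho$-isolated from $Z$, except with probability $e^{-cl}$.

For a word $w$ of length $l$ and $i<l$, take the test with sites $x_0,\dots,x_{l-1}$, mark $x_i$ and condition $\dist(x_l,z)\le2\rho^{A+1}$. Since the remaining letters preserve volume, its target has volume at most $C\rho^{(A+1)d}\leq C\rho^{A+2}$. Apply Lemma \ref{lem:moment} to the uniform measure on these tests, with $K=l$, at every point of the net. The probability of a failure is at most $\rho^{l-C}$, which is summable over large $l$ and $R\ge l$. When there is no failure, we obtain
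\[\PP\big(\dist(x_l,z)\le2\rho^{A+1}\big)\le e^{-cl}+Cl\rho^2\]
at the points of the net. Hence the same bound holds everywhere for the radius $\rho^{A+1}$.
\end{proof}

For a large integer $n$ and $q\ge2$ we write
\[X_q=X\big((\log n)^q\big),\qquad\rho_q=\exp\big(-(\log n)^{q+C_2}\big),\]
where $C_2$ is a large integer constant.

\begin{corollary}\label{cor:isolated}
There is $c_0>0$ such that almost surely the following holds for each $q$, all large $n$ and all $\sigma,x$. If $\abs Z\le n^4$ and $(\log n)^2\le m\le n'\le n$, then the probability that $x_0,\dots,x_{m-1}\in X_q$ and no $i<m$ is $\rho_q$-isolated from $Z$ in $x_0,\dots,x_{n'}$ is at most $e^{-c_0m}$.
\end{corollary}
\begin{proof}
Use Lemma \ref{lem:windows} with $k_2=\lceil C\log n\rceil$ and $k_1=\lceil C\log k_2\rceil$. Its two probabilistic hypotheses are given by Lemmas \ref{lem:first} and \ref{lem:second}.
\end{proof}

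\section{Jets of random words}\label{sec:jets}

Fix a small $\theta>0$ depending only on $d$, to be specified in \S\ref{sec:bands}. From now on $\eps$ is small and dyadic, and $n=\lceil C_0\log(1/\eps)\rceil$, where $C_0\geq2$ is so large that $e^{-c_0n}\le\eps^{2d+d_G}$. Thus $X_q$ grows as $\eps\to0$, and $1/\rho_q=\eps^{-o(1)}$.

Let $U_\eps=\{J\in G:\norm{J-I}\le\eps\}$. A \emph{box} is a set of jets of the form $Q\times J_0U_\eps$, where $Q$ is a cube of side $\eps^2$ in a chart. Its volume is comparable to $\eps^{2d+d_G}$. We write $J^{-T}$ for the inverse transpose of $J$, which gives the action on covectors.

\begin{proposition}\label{pro:jets}
There is $c>0$ such that almost surely, for each $q$ there is $q'\ge q$ with the following properties, for all small $\eps$, all $\sigma$ and all $x\in X_q$.
\begin{enumerate}
\item $\PP(x_0,\dots,x_n\in X_{q'})\ge9/10$.
\item For every box, the probability that $x_0,\dots,x_n\in X_q$ and the jet of $w_n$ at $x$ lies in the box is at most $\eps^{2d+d_G-\theta}$.
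\item For every unit covector $\xi$ at $x$ and every $j\le n$,
\[\PP\big(x_0,\dots,x_j\in X_q,\ \abs{Dw_j(x)^{-T}\xi}\le\eps^{\theta/3}\norm{Dw_j(x)^{-1}}\big)\le\eps^c.\]
\item For every unit covector $\xi$ at $x$ and every $j\le n$, at most a fraction $\eps^c$ of the words $w$ of length $j$ are such that the branch of $w$ \emph{ending} at $x$ lies in $X_q$ and $\abs{Dw(w^{-1}x)^T\xi}\le\eps^{\theta/2}$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1)--(3) it suffices to take $\sigma$, $x$ and the box or covector in a net with $e^{Cn}$ elements, if we replace $X_q$ by $X_{q+1}$ and relax the conditions defining the events by a constant factor. Put $\rho=\rho_{q+1}$. In each case we choose an integer $m$, a level $p$, and at most $n^3$ tests for each word, with at most $n+N$ sites and with mark $x_i$ for some $i<m$. We apply Lemma \ref{lem:moment} to the uniform measure on these tests, with $K=n^2$. The probability of a failure somewhere in the net is at most $e^{Cn}\rho^{n^2}$, which is summable. Corollary \ref{cor:isolated}, applied to the resulting set $Z$, then bounds the probability of the unwanted event by
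\begin{equation}\label{eq:scheme}
e^{-c_0m}+n^3\rho^{-A}p .
\end{equation}

(1) Take $m=\lceil(\log n)^2\rceil$, $q'=q+C_2+2$ and $t=\exp(-(\log n)^{q'})$. The first $m$ points of every branch lie in $X_{q+1}$. If $\delta(x_j)\le2t$, then $j\ge m$, and \eqref{eq:deep} gives $\dist(S_0^{m'}x_j,x_j)\le Ct$ for some $m'\le N$. For each $j$, $m'$ and $i<m$ we test this last condition, using the proper prefixes of the word $w_j0^{m'}$. The added sites have $\delta\le Ct$, so they are more than $\rho$ away from $x_i$. The map from the image point of the jet at the mark to $x_j$ preserves volume. So by Lemma \ref{lem:periodic} we can take $p=t^{c}$, and \eqref{eq:scheme} tends to zero.

(2) Take $m=n$ and test whether the jet of $w_n$ is in the enlarged box. By the invariance of $\Vol$ we can take $p=C\eps^{2d+d_G}$.

(3) Take $m=\lfloor\theta\log(1/\eps)/(20L)\rfloor$. The event is empty if $j<m$. Otherwise we test the inequality in (3). If the jet $(y,J)$ is used at the mark $x_i$, the derivative of $w_j$ becomes $\Lambda J\Lambda'$, where $\Lambda'=Dw_i(x)$ and $\Lambda$ depends only on $y$. Let $\xi'$ be the unit covector in the direction of $(J\Lambda')^{-T}\xi$. The inequality implies
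\[\abs{\Lambda^{-T}\xi'}\le C\eps^{\theta/3}e^{2Lm}\norm{\Lambda^{-T}}\le C\eps^{\theta/5}\norm{\Lambda^{-T}}.\]
So $\xi'$ is within $C\eps^{\theta/5}$ of a hyperplane determined by $y$. Since $G$ acts transitively on directions and $J$ ranges over a compact set, we can take $p=C\eps^{\theta/5}$.

(4) We have $hS_e^{-1}h^{-1}=F_e^{-1}h^{-1}$, and the pairs $(F_0^{-1},F_1^{-1})$ form a thin finite-dimensional family. So (3) applies to this system. We use the same $N$ for both systems; then their functions $\delta$ correspond under $h$ up to a bounded factor. The derivative of a volume-preserving map has norm at least one, and (4) follows.
\end{proof}

\section{Frequency bands of an invariant set}\label{sec:bands}

Fix $h$ satisfying the preceding almost sure statements, and fix $\sigma$. Let $u$ be the indicator function of a measurable set invariant under $S_0$ and $S_1$.

We use finitely many conservative charts defined on $B(0,3)$, such that the images of $B(0,1)$ cover $M$. In each chart we regard $u$ as a function on $\R^d$, set to zero outside $B(0,2)$. The image of a point under a word is always read in a chart where it lies in $B(0,1)$. Let $\Delta_\eps u=u*\Theta_\eps$ be the Littlewood--Paley pieces of $u$. Here $\Theta_\eps=\eps^{-d}\Theta(\cdot/\eps)$, and $\Theta$ is a Schwartz function with Fourier transform supported in $\{1/2\le\abs\xi\le2\}$. Put
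\[\mc E_q(\eps)=\sum_{\text{charts}}\int_{X_q\cap B(0,3/2)}\abs{\Delta_\eps u}^2 .\]

Let $\beta=1/(100d)$ and $\ell=\eps^{1-\beta}$. We write $a\lesssim b$ if $a\le\eps^{-C\theta}b$ for small $\eps$, with $C$ depending only on $d$. We choose $\theta$ so that the finitely many exponents $C\theta$ arising below are less than $\beta/4$. A quantity is \emph{negligible} if it is $O(\eps^j)$ for every $j$.

For a point $x$ and a random word, let $\tau$ be the first $j$ with $\norm{Dw_j(x)^{-1}}>\eps^{-\theta}$. Call $x$ \emph{slow} if $\PP(\tau>n)\ge1/2$, and \emph{fast} otherwise.

We will use the following distortion bound. If $j\le\min(\tau,n)$, then the first two derivatives of $w_j$ on $B(x,\eps^{1/2})$, and of $w_j^{-1}$ on $B(x_j,\eps^{2/3})$, are $\lesssim1$. Indeed, determinants equal one, so along the branch all subwords and their inverses have derivative $\lesssim1$. As long as $\norm{Dw_i(x)^{-1}Dw_i(z)-I}\le1/2$ for all $z\in B(x,\eps^{1/2})$, the image of this ball has diameter $\lesssim\eps^{1/2}$, and the next letter increases that norm by $\lesssim\eps^{1/2}$. Since $n\lesssim1$, the inequality persists up to time $j$. The other bounds follow from the chain rule.

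\begin{lemma}\label{lem:slow}
For each $q$ and small $\eps$, if $x\in X_q$ is slow then $\abs{\Delta_\eps u}\le\eps^{0.6}$ on $B(x,2\ell)$.
\end{lemma}
\begin{proof}
Write $\Theta=\sum_i\partial_i\Psi_i$ with $\Psi_i$ Schwartz. For $x'\in B(x,2\ell)$, let $\psi$ be the function $\eps^{-d}\Psi_i((x'-\cdot)/\eps)$, smoothly cut off outside $B(x',\ell)$. The cutoff causes a negligible error. So it suffices to prove $\eps\abs V\le\eps^{0.65}$, where $V=\int u\nabla\psi$. Assume $V\neq0$ and put $e=V/\abs V$.

By Proposition \ref{pro:jets}(1), the words of length $n$ with $\tau>n$ and branch in $X_{q'}$ have probability at least $2/5$. Their derivatives at $x$ lie in a ball of $G$ of Haar measure $\lesssim1$, which is covered by $\lesssim\eps^{-d_G}$ sets $J_0U_\eps$. Hence there are $J_0$ and a cube $Q$ of side $\eps^{4/3}$ such that those among these words whose jet is in $Q\times J_0U_\eps$ have probability $\gtrsim\eps^{4d/3+d_G}$.

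Fix one of them, $w'$, and let $e'$ be the unit vector in the direction of $Dw'(x)^{-T}e$. For $t\geq\eps^{2/3}$, the slab
\[\{y\in Q:\abs{e'\cdot(y-w'(x))}\le t\eps^{4/3}\}\]
is covered by $Ct\eps^{-2d/3}$ cubes of side $\eps^2$. By Proposition \ref{pro:jets}(2), those of our words that send $x$ into the slab have probability at most $Ct\eps^{4d/3+d_G-\theta}$. So for some $t\gtrsim1$, one of our words $w$ sends $x$ outside the slab.

Let $\gamma=(w')^{-1}\circ w$ and $v=\gamma(x)-x$. By the distortion bound, $v$ differs from $Dw'(x)^{-1}(w(x)-w'(x))$ by $\lesssim\eps^{8/3}$. Therefore
\[\abs v\lesssim\eps^{4/3},\qquad\abs{v\cdot e}\gtrsim\eps^{4/3},\qquad\norm{D\gamma(x)-I}\lesssim\eps ,\]
and $\abs{\gamma^{\pm1}(z)-(z\pm v)}\lesssim\ell^2$ on $B(x,5\ell)$. Taylor's formula gives
\[\norm{\psi\circ\gamma-\psi\circ\gamma^{-1}-2v\cdot\nabla\psi}_{L^1}\lesssim(\abs v/\eps)^3+\ell^2/\eps\lesssim\eps^{1-2\beta}.\]
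Since $\gamma$ preserves $u$ and the volume, $\int u\,(\psi\circ\gamma-\psi\circ\gamma^{-1})=0$. Thus $\abs{v\cdot V}\lesssim\eps^{1-2\beta}$, and so $\eps\abs V\lesssim\eps^{2/3-2\beta}$.
\end{proof}

For the fast points we use wave packets. Fix $\varphi\in C_c^\infty(B(0,1))$ with $\norm\varphi_2=1$, and put
\[\varphi_{x,\xi}(z)=\ell^{-d/2}\varphi\big((z-x)/\ell\big)e^{i\xi\cdot(z-x)},\qquad Wf(x,\xi)=\langle f,\varphi_{x,\xi}\rangle .\]
We use the measure $dx\,d\xi/(2\pi)^d$, and write $Y^t$ for the open $t$-neighborhood of a set $Y$. By Plancherel's theorem $W$ is an isometry, and
\[\int_{Y\times\R^d}\abs{Wf}^2\le\int_{Y^\ell}\abs f^2,\qquad\int_Y\abs f^2\le\int_{Y^\ell\times\R^d}\abs{Wf}^2 .\]
Let $\mc A=\{1/(4\eps)\le\abs\xi\le4/\eps\}$ and $\mc A'=\{4/\eps\le\abs\xi\le1/(4\eps^2)\}$. Up to negligible errors,
\begin{align}
\int_Y\abs{\Delta_\eps u}^2&\le C\int_{Y^{2\ell}\times\mc A}\abs{Wu}^2,\label{eq:in}\\
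\int_{Y\times\mc A'}\abs{Wu}^2&\le Cn\sum_{\eps^2\le\eps'\le\eps}\int_{Y^\ell}\abs{\Delta_{\eps'}u}^2,\label{eq:out}
\end{align}
the sum being over dyadic $\eps'$. For \eqref{eq:in}, note that $W\Delta_\eps u$ is negligible outside $\R^d\times\mc A$, that it equals the convolution of $Wu$ with $\Theta_\eps$ in the variable $x$, and that $\Theta_\eps$ is negligible outside $B(0,\ell)$. For \eqref{eq:out}, note that the transform under $W$ of $u-\sum\Delta_{\eps'}u$ is negligible on $\R^d\times\mc A'$.

\begin{lemma}\label{lem:transport}
Let $w$ be a word of length at most $n$. Let $E$ be a measurable set of pairs $(x,\xi)$ with $\xi\in\mc A$ and $\abs w\le\tau$ at $x$. Let $E^+$ be the set of $(y,\zeta)$ such that
\[\abs{y-w(x)}<\eps^{3/4}\quad\text{and}\quad\abs{\zeta-Dw(x)^{-T}\xi}<\eps^{-1+\beta/2}\]
for some $(x,\xi)\in E$. Then $\int_E\abs{Wu}^2\le C\int_{E^+}\abs{Wu}^2+C\eps^{1.8}$.
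\end{lemma}
\begin{proof}
Splitting $E$ into boundedly many pieces, we may use one chart at the source and one at the image. Let $F$ be supported in $E$ with $\norm F_2=1$, and let $f=W^*F=\int_EF(x,\xi)\varphi_{x,\xi}$. By invariance,
\[\langle Wu,F\rangle=\langle u,f\rangle=\langle u,f\circ w^{-1}\rangle=\langle Wu,W(f\circ w^{-1})\rangle .\]
The part of the last integral over $E^+$ is at most $\norm{Wu}_{L^2(E^+)}$.

To bound the rest, fix $(x,\xi)\in E$. The function $\varphi_{x,\xi}\circ w^{-1}$ is supported in a ball around $w(x)$ of radius $\lesssim\ell$. Replacing $w$ by its affine approximation at $x$ changes this function by $\lesssim\ell^2/\eps=\eps^{1-2\beta}$ in $L^2$. After that replacement it is a packet of frequency $Dw(x)^{-T}\xi$, whose amplitude varies on a scale $\gtrsim\ell$. Integrating by parts, its transform is negligible outside $E^+$. So $W(\varphi_{x,\xi}\circ w^{-1})$ has $L^2$ norm $\lesssim\eps^{1-2\beta}$ outside $E^+$. It is supported over a ball of radius $\lesssim\ell$, over which $Wu$ has $L^2$ norm $\lesssim\ell^{d/2}$, because $\abs u\leq1$.

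Finally $\norm F_1\le C\eps^{-d/2}$. So the rest of the integral is
\[\lesssim\eps^{-d/2}\ell^{d/2}\eps^{1-2\beta}=\eps^{1-2\beta-d\beta/2},\]
which is less than $\eps^{0.9}$. Take the supremum over $F$.
\end{proof}

\begin{proposition}\label{pro:bands}
There is $c>0$ such that for each $q$ there is $q''$ for which, for all small $\eps$,
\[\mc E_q(\eps)\le\eps^c\sum_{\eps^2\le\eps'\le\eps}\mc E_{q''}(\eps')+C\eps^{1.2}.\]
\end{proposition}
\begin{proof}
Work in one source chart. Let $Y$ be the set of points of $X_q\cap B(0,3/2)$ at distance at least $2\ell$ from all slow points of $X_{q+1}$. By Lemma \ref{lem:slow}, the points outside $Y$ contribute at most $C\eps^{1.2}$. Since $\delta$ is Lipschitz, $Y^{2\ell}$ is contained in $X_{q+1}$, and it consists of fast points. Let $q'$ be given by Proposition \ref{pro:jets} for $q+1$.

For a word $w$ of length at most $n$, let $E_w$ be the set of $(x,\xi)\in Y^{2\ell}\times\mc A$ such that $\tau=\abs w$ at $x$, the branch of $w$ from $x$ lies in $X_{q'}$, and
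\[\abs{Dw(x)^{-T}\xi}\ge\eps^{-2\theta/3}\abs\xi .\]
Parts (1) and (3) of Proposition \ref{pro:jets} give
\begin{equation}\label{eq:lower}
\sum_w2^{-\abs w}1_{E_w}\ge\frac12-\frac1{10}-n\eps^c\ge\frac13\quad\text{on }Y^{2\ell}\times\mc A .
\end{equation}

Suppose that $(y,\zeta)\in E_w^+$ arises from $(x,\xi)\in E_w$. Then $\eps^{-1-2\theta/3}/C\le\abs\zeta\le C\eps^{-1-\theta}$, so $\zeta\in\mc A'$. By the distortion bound, the branch of $w$ ending at $y$ stays within $\eps^{2/3}$ of the branch from $x$, so it lies in $X_{q'+1}$. Also
\[\abs{Dw(w^{-1}y)^T\zeta-\xi}\lesssim\eps^{3/4}\abs\zeta+\eps^{-1+\beta/2}.\]
Hence $\abs{Dw(w^{-1}y)^T\zeta}\le C/\eps$, which is smaller than $\eps^{\theta/2}\abs\zeta$ by a factor tending to zero. By Proposition \ref{pro:jets}(4),
\begin{equation}\label{eq:upper}
\sum_w2^{-\abs w}1_{E_w^+}\le n\eps^c\,1_{X_{q'+1}\times\mc A'} .
\end{equation}

Now apply in turn \eqref{eq:in}, \eqref{eq:lower}, Lemma \ref{lem:transport}, \eqref{eq:upper} and \eqref{eq:out}. The errors from Lemma \ref{lem:transport} add up to at most $Cn\eps^{1.8}$, since $\sum_w2^{-\abs w}\le n+1$. The image points lie within $\eps^{3/4}$ of $B(0,1)$ in their charts. The $\ell$-neighborhood of $X_{q'+1}$ lies in $X_{q'+2}$, and this set only grows when $\eps$ is replaced by $\eps'\le\eps$. The claim follows with $q''=q'+2$ and a smaller $c$.
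\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

Both theorems of the introduction are consequences of a more precise statement. We derive them from it first, and prove it afterwards.

\begin{theorem}\label{th:random}
Let $\mc K$ be a thin finite-dimensional family, and let $h$ be the random diffeomorphism of \S\ref{sec:random}. Almost surely, $\IFS(F_0h,F_1h)$ is ergodic for every $(F_0,F_1)\in\mc K$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:fixed} assuming Theorem \ref{th:random}]
For a pair $(f,g)$ put $\mc L\phi=(\phi\circ f+\phi\circ g)/2$. By strict convexity, the fixed vectors of $\mc L$ in $L^2$ are the functions invariant under both maps. For $\phi$ in a countable dense set of continuous functions and $j\ge1$, let $\mc U_{\phi,j}$ be the set of pairs such that
\[\Big\|\frac1n\sum_{i<n}\mc L^i\phi-\int\phi\Big\|_2<\frac1j\quad\text{for some }n .\]
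This set is $C^0$ open. By the mean ergodic theorem, a pair is ergodic exactly when it belongs to all the sets $\mc U_{\phi,j}$. The families contained in a given $\mc U_{\phi,j}$ form an open set, and it remains to see that this set is dense.

Take a $C^r$ family $(f_\sigma,g_\sigma)$ and a finite $r'$ with $2\le r'\le r$. The family is continuous in $\sigma$ for the $C^2$ topology and Lipschitz for the $C^1$ distance, so its image is finite-dimensional. By Lemma \ref{lem:periodic} with $m=1$, there is $h_1$ arbitrarily $C^{r'}$-close to the identity such that the maps $f'_\sigma=f_\sigma h_1$ satisfy \eqref{eq:thinf} uniformly in $\sigma$. Then the pairs $(g_\sigma,f'_\sigma g_\sigma)$ form a thin finite-dimensional family. Theorem \ref{th:random} gives $h_2$, arbitrarily $C^{r'}$-close to the identity, such that all the pairs $(g_\sigma h_2,f'_\sigma g_\sigma h_2)$ are ergodic.

The pair $(f_\sigma h_1,g_\sigma h_2)$ generates the same group, so it lies in $\mc U_{\phi,j}$ for every $\sigma$. By compactness this remains true when $h_1$ and $h_2$ are replaced by long partial compositions, which are smooth. This proves density for $r\geq2$.

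For Theorem \ref{th:fixed}, use the same argument with $f_\sigma=f$ and $h_1=\mathrm{id}$. For $k=0$ and $r=1$, it is enough to recall that $\diff^\infty_\omega(M)$ is dense in $\diff^1_\omega(M)$, by \cite{Ze} in the symplectic case and \cite{Av} in the volume-preserving case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:random}]
Let $h$, $\sigma$ and $u$ be as in \S\ref{sec:bands}. Consider the assertion that $\mc E_q(\eps)=O(\eps^s)$ for every $q$. It holds for $s=0$. If it holds for some $s\geq0$, then Proposition \ref{pro:bands} gives it for $\min(s+c/2,\,1.2)$, because $c$ does not depend on $q$. After finitely many steps we reach $s=1.2$.

Let $B$ be a small ball in a chart, with closure disjoint from $P$. Then $B\subset X_2$ for small $\eps$, so $\norm{\Delta_\eps u}_{L^2(B)}=O(\eps^{0.6})$. On a smaller concentric ball $B'$, Bernstein's inequality gives
\[\norm{\Delta_\eps u(\cdot+t)-\Delta_\eps u}_{L^2(B')}=O\big(\min(1,\abs t/\eps)\,\eps^{0.6}\big).\]
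Summing over dyadic $\eps$, we find $\norm{u(\cdot+t)-u}_{L^2(B')}=O(\abs t^{0.6})$. Since $u$ takes only the values $0$ and $1$, this means that
\[\norm{u(\cdot+t)-u}_{L^1(B')}=O(\abs t^{1.2}).\]
So the distributional gradient of $u$ vanishes on $B'$. Thus $u$ is locally constant almost everywhere on $M\sm P$. This set is connected and has full volume, so $u$ is constant almost everywhere.
\end{proof}

\end{document}
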